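\documentclass{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{problem}[subsection]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\makeatletter
\let\c@equation\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newcommand{\PP}{\mathbb P}
\newcommand{\conj}{\mathrm{conj}}

\title[The generalized Shapiro and Shapiro conjecture]
{A short proof of the generalized\\ Shapiro and Shapiro conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a meromorphic function on a compact real curve is real up to
a M\"obius transformation whenever all its critical points are real. This
contains Degtyarev's theorem and removes its restriction
$g>\frac14d^2+O(d)$ on the genus. The proof is one application of Stokes'
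formula.
\end{abstract}

\maketitle

\section{Introduction}

In 1993, B.~and M.~Shapiro conjectured that a rational curve
$\PP^1\to\PP^n$ whose Wronskian has only real zeros is projectively
equivalent to a real curve. For $n=1$, the claim is that a rational
function with only real critical points becomes real when composed with a
suitable M\"obius transformation. This case was proved by A.~Eremenko and
A.~Gabrielov~\cite{EG1}, who compared the numbers of real and complex
functions with prescribed critical points; see also \cite{EG2}
and~\cite{PW}. The general case is a theorem of E.~Mukhin, V.~Tarasov, and
A.~Varchenko~\cite{MTV}, who derived it from the symmetry of the Gaudin
Hamiltonians. A topological proof was found later by J.~Levinson and
K.~Purbhoo~\cite{LP}.

T.~Ekedahl, B.~Shapiro, and M.~Shapiro asked whether the statement for
$n=1$ remains true in positive genus. Below, a \emph{curve} is a compact
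connected Riemann surface, a \emph{real structure} on a curve~$C$ is an
anti-holomorphic involution $c\colon C\to C$, and the \emph{real points}
are the fixed points of~$c$. A holomorphic map $f\colon C\to\PP^1$ is
\emph{real} with respect to a real structure~$c'$ on~$\PP^1$ if
$f\circ c=c'\circ f$.

\begin{problem}[see~\cite{ESS}]\label{problem}
Consider a curve~$C$ with a real structure and a non-constant holomorphic
map $f\colon C\to\PP^1$. Suppose that
\begin{enumerate}
\item the critical points of~$f$ are simple and have distinct images, and
\item each critical point of~$f$ is real.
\end{enumerate}
Must $\PP^1$ have a real structure with respect to which $f$ is real?
\end{problem}

If the answer is positive for all curves of genus $g\ge0$ and all maps of
degree $d\ge1$, one says that $(g,d)$ has the \emph{total reality
property}. Apart from $g=0$, the literature covers the following cases:
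\begin{itemize}
\item[--] $d\le3$, or $d$ is prime and $g>\frac13(d^2-4d+3)$,
see~\cite{ESS};
\item[--] $d=4$, see~\cite{DE};
\item[--] $g>G_0(d)$, see A.~Degtyarev~\cite{D}, where
\[
G_0(2k)=k^2-2k,\qquad G_0(2k-1)=k^2-\tfrac{10}3k+\tfrac73.
\]
\end{itemize}
Recently, B.~Shapiro~\cite{S} lowered the threshold to $\frac19d^2+O(d)$
under an assumption on the singularities of an auxiliary curve. The pairs
with $d\ge5$ and $1\le g\le G_0(d)$ are listed in~\cite{S} as open.

Our main result needs neither a bound on the genus nor the genericity
condition~\ref{problem}(1).

\begin{theorem}\label{th.main}
Let $C$ be a curve with a real structure~$c$, and let
$f\colon C\to\PP^1$ be a non-constant holomorphic map whose critical
points are all real. Then $f$ is real with respect to some real structure
on~$\PP^1$.
\end{theorem}

\begin{corollary}
Every pair $(g,d)$ has the total reality property. In particular, so does
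every pair with $g>G_0(d)$, which is the main theorem of~\cite{D}.\qed
\end{corollary}

\begin{remark}
The proof in~\cite{D} perturbs a cuspidal curve on the ellipsoid to a
pseudo-holomorphic one and studies the ramified double covering by means
of discriminant forms and Alexander modules. The bound in~\cite{S} rests on
the orbifold Bogomolov--Miyaoka--Yau inequality. We use only the Schwarzian
derivative and Stokes' formula. None of the results listed above is
assumed, not even the case $g=0$, which therefore gets a new proof as well.
\end{remark}

\subsection{Contents of the paper}
In \S\ref{S.reduction}, Theorem~\ref{th.main} is deduced from a statement
about two functions with the same critical points, Theorem~\ref{th.pair}.
The classical facts on the Schwarzian derivative that we need are collected
in \S\ref{S.Schwarzian}. In \S\ref{S.form}, we attach to a pair of
functions a $1$-form~$\omega$ such that $i\,d\omega\ge0$. In
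\S\ref{S.proof}, we check that $\omega$ is bounded near the critical points
and integrate.

\subsection{Sources of the method}
The comparison of~$f$ with its conjugate map in \S\ref{S.reduction} comes
from~\cite{ESS}. The computation in \S\ref{S.form} is modelled on the
classical proof, by Lagrange's identity, that Sturm--Liouville eigenvalues
are real. It was suggested by the analytic Langlands correspondence of
J.~Teschner and P.~Etingof, E.~Frenkel, and D.~Kazhdan, see~\cite{EFK}.
There, single-valued pairings of holomorphic and anti-holomorphic solutions
serve as eigenfunctions, and reality is tied to self-adjointness, as it is
in~\cite{MTV}. For $h=f$, our pairing~\eqref{eq.psi} reduces to
$2i\operatorname{Im}f/|f'|$, an expression familiar from uniformization and
from the theory of projective structures with real monodromy,
\emph{cf.}~\cite{F}.

\section{The reduction}\label{S.reduction}

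We first eliminate the real structure from the problem. Throughout, a bar
means complex conjugation of the \emph{values}, with
$\overline\infty=\infty$; thus, $\bar h$ is anti-holomorphic if $h$ is
holomorphic. A multiple pole counts as a critical point.

\begin{theorem}\label{th.pair}
Let $C$ be a curve, and let $f,h\colon C\to\PP^1$ be non-constant
holomorphic maps such that
\begin{enumerate}
\item $f$ and~$h$ have the same critical points, with the same ramification
indices;
\item $f(p)=\overline{h(p)}$ at each critical point~$p$.
\end{enumerate}
Then $h=\varphi\circ f$ for a M\"obius transformation~$\varphi$.
\end{theorem}

\subsection{Theorem~\ref{th.pair} implies Theorem~\ref{th.main}}
\label{s.reduction}
Given~$f$ as in Theorem~\ref{th.main}, put $h=\conj\circ f\circ c$, where
$\conj$ is the complex conjugation of~$\PP^1$. This map is holomorphic, and
its ramification index at a point~$p$ equals that of~$f$ at~$c(p)$. Since
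$c$ fixes each critical point of~$f$, both hypotheses of
Theorem~\ref{th.pair} hold. Hence $h=\varphi\circ f$, that is,
$f\circ c=c'\circ f$ for the anti-holomorphic map $c'=\conj\circ\varphi$.
Then $c'\circ c'\circ f=f\circ c\circ c=f$ and, since $f$ is surjective,
$c'$ is an involution.\qed

\section{The Schwarzian derivative}\label{S.Schwarzian}

Everything in this section is classical, see, \emph{e.g.},
\cite[Chapter~10]{H}. We include the short verifications.

\subsection{}\label{s.S}
The \emph{Schwarzian derivative} of a non-constant meromorphic function~$f$
in a local coordinate~$z$ is
\[
S_f=\Bigl(\frac{f''}{f'}\Bigr)'-\frac12\Bigl(\frac{f''}{f'}\Bigr)^2.
\]
Let $t$ be another coordinate and $\lambda=dz/dt$. By the chain rule, the
Schwarzian derivative of~$f$ in the coordinate~$t$ is $\lambda^2S_f$ plus
the Schwarzian derivative of~$z(t)$. The last term does not depend on~$f$.
Hence, a difference $S_f-S_h$ is merely multiplied by~$\lambda^2$.

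\subsection{}\label{s.basis}
Assume that $f$ has no critical points in a coordinate disk~$U$. Then
$1/f'$ is holomorphic in~$U$, with a double zero at each pole of~$f$ and no
other zeros. Therefore, there is a pair of \emph{holomorphic} functions
$f_0,f_1$ in~$U$, unique up to a common sign, such that
\[
f_0^2=1/f',\qquad f_1=ff_0.
\]

\begin{lemma}\label{l.ode}
In the notation of~\ref{s.basis}, the function $S_f$ is holomorphic in~$U$,
and $f_0,f_1$ form a basis of solutions of the equation
$y''=-\frac12S_fy$.
\end{lemma}

\begin{proof}
One has $f_0'=-\frac12(f''/f')f_0$, and one more differentiation gives
$f_0''=-\frac12S_ff_0$. Next, $f_0f_1'-f_0'f_1=f_0^2f'=1$. Hence
$f_0f_1''=f_0''f_1$, so that $f_1$ solves the same equation. As their
Wronskian is~$1$, the functions $f_0,f_1$ are linearly independent and have
no common zeros. In particular, $S_f=-2f_0''/f_0=-2f_1''/f_1$ has no poles.
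\end{proof}

\begin{corollary}\label{c.Mobius}
If $f$ and~$h$ have no critical points in~$U$ and $S_f=S_h$, then
$h=\varphi\circ f$ in~$U$ for a M\"obius transformation~$\varphi$.
\end{corollary}

\begin{proof}
One has $f=f_1/f_0$ and $h=h_1/h_0$, where $f_0,f_1$ and $h_0,h_1$ are two
bases of the same vector space.
\end{proof}

\section{The form $\omega$}\label{S.form}

In this section, $f,h\colon C\to\PP^1$ are arbitrary non-constant
holomorphic maps, and $R\subset C$ is the finite set of points critical for
at least one of them.

\subsection{}\label{s.omega}
Let $U\subset C\smallsetminus R$ be a disk with a coordinate $z=x+iy$. Write
$\partial=\partial/\partial z$; this operator annihilates anti-holomorphic
functions. Choose $f_0,f_1$ and $h_0,h_1$ as in~\ref{s.basis} and put
\begin{equation}\label{eq.psi}
\psi=f_1\bar h_0-f_0\bar h_1=(f-\bar h)f_0\bar h_0.
\end{equation}
The first expression shows that $\psi$ is smooth in the whole of~$U$,
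including the poles of $f$ and~$h$. Further, put
\[
q=S_f-S_h,\qquad
w=\psi\,\partial\bar\psi-\bar\psi\,\partial\psi,\qquad
\omega=\bar q\,w\,d\bar z.
\]

\begin{lemma}\label{l.global}
The local forms~$\omega$ patch to a smooth $1$-form on
$C\smallsetminus R$.
\end{lemma}

\begin{proof}
If $\psi$ is multiplied by a smooth \emph{real} function~$\mu$, then $w$ is
multiplied by~$\mu^2$, as the terms containing $\partial\mu$ cancel. In
particular, the choice of signs in~\ref{s.basis} does not affect~$\omega$.

Now, pass to another coordinate~$t$, and let $\lambda=dz/dt$. Each of the
pairs $(f_0,f_1)$, $(h_0,h_1)$ is multiplied by $\pm\lambda^{-1/2}$, so that
$\psi$ is multiplied by the real function $\pm|\lambda|^{-1}$. Since
$\partial/\partial t=\lambda\partial$, the function~$w$ is multiplied by
$\lambda|\lambda|^{-2}=\bar\lambda^{-1}$. By~\ref{s.S}, the
function~$\bar q$ is multiplied by~$\bar\lambda^2$. Finally,
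$d\bar t=\bar\lambda^{-1}d\bar z$, and the three factors cancel.
\end{proof}

\begin{lemma}\label{l.positive}
One has $i\,d\omega=|q\psi|^2\,dx\wedge dy$.
\end{lemma}

\begin{proof}
The function~$\psi$ is a combination of $f_0,f_1$ with anti-holomorphic
coefficients. Likewise, $\bar\psi=\bar f_1h_0-\bar f_0h_1$ is a combination
of $h_0,h_1$ with anti-holomorphic coefficients. Hence, by
Lemma~\ref{l.ode},
\[
\partial^2\psi=-\tfrac12S_f\,\psi,\qquad
\partial^2\bar\psi=-\tfrac12S_h\,\bar\psi,
\]
and
$\partial w=\psi\,\partial^2\bar\psi-\bar\psi\,\partial^2\psi
=\frac12q|\psi|^2$.
Since $q$ is holomorphic, $\partial\bar q=0$. Thus,
\[
d\omega=\bar q\,\partial w\,dz\wedge d\bar z
=\tfrac12|q\psi|^2\,dz\wedge d\bar z
=-i\,|q\psi|^2\,dx\wedge dy.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{th.main}}\label{S.proof}

In view of~\ref{s.reduction}, only Theorem~\ref{th.pair} remains to be
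proved. Let $f$ and~$h$ satisfy its hypotheses, and let $R$ be their common
critical set.

We can assume that all critical values are finite. Indeed, pick a real
number $s\notin f(R)$; then also $s\notin h(R)$. Replacing $f$ and~$h$ with
$1/(f-s)$ and $1/(h-s)$ affects neither the hypotheses nor the conclusion.
After this normalization, let $\omega$ be the form constructed in
\S\ref{S.form}.

\subsection{The estimate at a critical point}\label{s.estimate}
Let $z$ be a coordinate centered at a point $p\in R$, let $r=|z|$, and let
$m$ be the common ramification index of $f$ and~$h$ at~$p$. Each of $f'$,
$h'$ is $z^{m-1}$ times a holomorphic function not vanishing at~$p$. Hence,
both $f''/f'$ and $h''/h'$ have the form $(m-1)/z+(\text{holomorphic})$,
and both $S_f$ and $S_h$ have the form $(1-m^2)/(2z^2)+O(r^{-1})$. The
double poles cancel in the difference:
\[
q=O(r^{-1}).
\]

In a punctured neighborhood of~$p$, the functions $f_0$, $h_0$, and~$\psi$
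are defined up to sign, which does not matter for the estimates. Both
$|f_0|$ and $|h_0|$ lie between two positive constant multiples of
$r^{(1-m)/2}$. Since $f(p)=\overline{h(p)}$, one has $f-\bar h=O(r^m)$, and
\eqref{eq.psi} gives
\[
\psi=O(r).
\]
Differentiating the last expression in~\eqref{eq.psi} and its conjugate, we
obtain
\[
\partial\psi=\frac{\bar h_0}{f_0}-\frac{f''}{2f'}\,\psi=O(1),\qquad
\partial\bar\psi=-\frac{\bar f_0}{h_0}-\frac{h''}{2h'}\,\bar\psi=O(1).
\]
Therefore, $w=O(r)$, and the coefficient $\bar qw$ of~$\omega$ is bounded
near~$p$.

\subsection{The integration}
Fix a coordinate as in~\ref{s.estimate} at each point of~$R$ and, for small
$\varepsilon>0$, let $C_\varepsilon$ be the curve~$C$ with the disks
$|z|<\varepsilon$ removed. By Lemma~\ref{l.global}, Stokes' formula,
and~\ref{s.estimate},
\[
\int_{C_\varepsilon}i\,d\omega=\int_{\partial C_\varepsilon}i\,\omega
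=O(\varepsilon).
\]
By Lemma~\ref{l.positive}, the integrand on the left is non-negative, and
the domains~$C_\varepsilon$ increase and exhaust $C\smallsetminus R$ as
$\varepsilon\to0$. Hence, the integrand vanishes: $q\psi=0$ in any
coordinate disk $U\subset C\smallsetminus R$.

The function~$\psi$ cannot vanish on a non-empty open set: by
\eqref{eq.psi}, on a smaller open set $f=\bar h$ would be both holomorphic
and anti-holomorphic, and $f$ would be constant. Thus, $q=0$ in~$U$. By
Corollary~\ref{c.Mobius}, one has $h=\varphi\circ f$ in~$U$ for a M\"obius
transformation~$\varphi$ and, since $C$ is connected, this identity holds
on the whole of~$C$. This proves Theorems~\ref{th.pair}
and~\ref{th.main}.\qed

\begin{remark}
Hypothesis~\ref{th.pair}(2) is what makes $\psi$ small near~$R$, and it
cannot be dropped: four generic points of~$\PP^1$ are the critical points
of two cubic rational functions that do not differ by a M\"obius
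transformation, \emph{cf.}~\cite{EG1}. In Theorem~\ref{th.main}, this is
where we need the critical points to be fixed by~$c$ rather than just
permuted by it.
\end{remark}

\begin{thebibliography}{MTV}

\bibitem[D]{D}
A.~Degtyarev,
\emph{Towards the generalized Shapiro and Shapiro conjecture},
\texttt{arXiv:0807.2044}.

\bibitem[DE]{DE}
A.~Degtyarev, T.~Ekedahl, I.~Itenberg, B.~Shapiro, M.~Shapiro,
\emph{On total reality of meromorphic functions},
Ann. Inst. Fourier \textbf{57} (2007), no.~6, 2015--2030.

\bibitem[ESS]{ESS}
T.~Ekedahl, B.~Shapiro, M.~Shapiro,
\emph{First steps towards total reality of meromorphic functions},
Mosc. Math. J. \textbf{6} (2006), no.~1, 95--106.

\bibitem[EG1]{EG1}
A.~Eremenko, A.~Gabrielov,
\emph{Rational functions with real critical points and the B. and
M.~Shapiro conjecture in real enumerative geometry},
Ann. of Math. (2) \textbf{155} (2002), no.~1, 105--129.

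\bibitem[EG2]{EG2}
A.~Eremenko, A.~Gabrielov,
\emph{Elementary proof of the B. and M.~Shapiro conjecture for rational
functions}, \texttt{arXiv:math/0512370}.

\bibitem[EFK]{EFK}
P.~Etingof, E.~Frenkel, D.~Kazhdan,
\emph{An analytic version of the Langlands correspondence for complex
curves}, \texttt{arXiv:1908.09677}.

\bibitem[F]{F}
G.~Faltings,
\emph{Real projective structures on Riemann surfaces},
Compositio Math. \textbf{48} (1983), no.~2, 223--269.

\bibitem[H]{H}
E.~Hille,
\emph{Ordinary differential equations in the complex domain},
Wiley, New York, 1976.

\bibitem[LP]{LP}
J.~Levinson, K.~Purbhoo,
\emph{A topological proof of the Shapiro--Shapiro conjecture},
Invent. Math. \textbf{226} (2021), 521--578.

\bibitem[MTV]{MTV}
E.~Mukhin, V.~Tarasov, A.~Varchenko,
\emph{The B. and M.~Shapiro conjecture in real algebraic geometry and the
Bethe ansatz}, Ann. of Math. (2) \textbf{170} (2009), no.~2, 863--881.

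\bibitem[PW]{PW}
E.~Peltola, Y.~Wang,
\emph{Large deviations of multichordal $\mathrm{SLE}_{0+}$, real rational
functions, and zeta-regularized determinants of Laplacians},
J. Eur. Math. Soc. \textbf{26} (2024), 469--535.

\bibitem[S]{S}
B.~Shapiro,
\emph{Total reality of meromorphic functions in positive genus},
\texttt{arXiv:2612.44853}.

\end{thebibliography}

\end{document}
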